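\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\s}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\an}[1]{\langle #1\rangle}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{corollary*}{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\begin{document}
\title{The connectivity threshold for inertia groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $\varepsilon>0$ and large $m$, the inertia group of a $(\frac13+\varepsilon)m$-connected $m$-manifold consists of boundaries of parallelizable manifolds, and so vanishes when $m$ is even. Products $M^{2n}\times\s^k$ show that $\frac13$ is the best possible constant. For homotopy spheres bounding highly connected manifolds, we find the corresponding constant at each prime $p$ to be $1/(p+1)$. This proves two conjectures and answers a question of Burklund, Hahn and Senger. The proof also gives their conjectured line of slope $\frac16$ in the mod $2$ Adams spectral sequence, up to a sublinear error.
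\end{abstract}
\maketitle

\section{Introduction}

Manifolds in this paper are smooth, compact and oriented, and diffeomorphisms preserve orientation. The simplest way to alter the smooth structure of a closed $m$-manifold $N$ is to add a homotopy sphere, and a diffeomorphism classification has to decide when this produces something new. The group $\Theta_m$ of homotopy spheres contains the cyclic subgroup $bP_{m+1}$ of boundaries of parallelizable manifolds, which is zero for even $m$. The quotient embeds in the cokernel of the $J$-homomorphism \cite{KM} and is unknown in general.

\begin{defn}
The \emph{inertia group} $I(N)$ consists of those $\Sigma\in\Theta_m$ for which $N\#\Sigma$ is diffeomorphic to $N$. Its subgroup $I_c(N)$, the \emph{concordance inertia group}, is the kernel of the map $\Theta_m=\pi_m(Top/O)\to[N,Top/O]$ induced by the degree one map $N\to\s^m$.
\end{defn}

Without hypotheses on $N$, the inertia group can be all of $\Theta_m$ \cite{Win}. Basu, Kasilingam and Sarkar \cite{BKS} computed $I_c(M\times\s^k)$ in a range of $k$ for $4$-manifolds and simply connected $5$-manifolds $M$, by composing homotopy spheres with the stable attaching map of the top cell of $M$. The groups they found are often nonzero. High connectivity, on the other hand, forces inertia groups to be small. For $(n-1)$-connected $2n$-manifolds this is the work of Wall, Kosinski and Stolz \cite{Sto}, completed in \cite{BHS1,SZ}. Burklund, Hahn and Senger \cite{BHS2} proved that $I(N)\subseteq bP_{m+1}$ when $N$ is $(\frac5{12}+\varepsilon)m$-connected and $m$ is large. We find the exact constant. The extremal manifolds are higher dimensional analogues of the products in \cite{BKS}.

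\begin{maintheorem}\label{A}\leavevmode
\begin{enumerate}
\item For every $\varepsilon>0$ there is an $m_0$ such that every closed $\lfloor(\frac13+\varepsilon)m\rfloor$-connected manifold $N$ of dimension $m\geq m_0$ satisfies $I(N)\subseteq bP_{m+1}$. In particular, $I(N)=0$ if $m$ is even.
\item Let $n=2^j-8$ with $j\geq4$, and let $M$ be the linear $\s^n$-bundle over $\s^n$ given by a generator of $\pi_n(BO(n+1))$. For $k=n+15$ and $k=n+16$, the $(n-1)$-connected manifold $M\times\s^k$ satisfies $I_c(M\times\s^k)\not\subseteq bP_{2n+k+1}$.
\end{enumerate}
(See Theorems \ref{inertia} and \ref{products}.)
\end{maintheorem}

The underlying problem is to decide which homotopy spheres bound $(n-1)$-connected manifolds. In terms of bordism, it concerns the group
\[K_m(n)=\ker\bigl(\pi_m^s\to\pi_m MO\an n\bigr).\]
Following \cite{BHS2}, let $\alpha(n)$ be the least $m$ with $K_m(n)\not\subseteq\im J$, and let $\alpha_p(n)$ be the least $m$ with $K_m(n)_{(p)}\not\subseteq\im J$. The main result of \cite{BHS2} is that $\liminf\alpha(n)/n\geq\frac{12}5$. Conjecture 1.10 there predicts the lower bound $3$. Question 2.5 there asks whether $3$ is attained, notes that no estimate of the upper limit is known, and conjectures that $\liminf\alpha_p(n)/n=p+1$.

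\begin{maintheorem}\label{B}
For every prime $p$,
\[\liminf_{n\to\infty}\frac{\alpha_p(n)}n=p+1.\]
Moreover, $\liminf\alpha(n)/n=3$ and $\limsup\alpha(n)/n\leq5$.

\noindent(This combines Corollary \ref{plocal}, Theorems \ref{two} and \ref{odd}, and Proposition \ref{integral}.)
\end{maintheorem}

Stolz \cite[pp.~XX--XXI]{Sto} observed that the lower bound $3$ would follow if all classes above a line of slope $\frac16$ in the mod $2$ Adams spectral sequence were $v_1$-periodic. The existence of this line is \cite[Conjecture 1.9]{BHS2}. Davis and Mahowald \cite{DM89} obtained slope $\frac3{10}$, and Burklund \cite[Appendix B]{BHS1} obtained $\frac14$ with a sublinear error. For the mod $2$ Moore spectrum the known slope is $\frac15$ \cite{BHS1,Cha}.

\begin{maintheorem}\label{C}
Fix a prime $p$. A nonzero element of $(\pi_m^s)_{(p)}$ that vanishes in the $K$-local sphere has mod $p$ Adams filtration at most
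\[\frac m{2p^2-2}+o(m).\]
(See Theorem \ref{line}.)
\end{maintheorem}

The new case is $p=2$. The odd primary line is due to Burklund, as reported in \cite[\S1]{BHS2}. We obtain a constant intercept for every finite torsion spectrum, but for the sphere we do not remove the error term, which the literal form of \cite[Conjecture 1.9]{BHS2} would require. Our constants, including $m_0$, are not effective.

For products we obtain the following, which is asymptotically sharp by Theorem \ref{A}(2).

\begin{corollary*}
Let $\varepsilon>0$ and let $n$ be large. If $M$ is a closed $(n-1)$-connected $2n$-manifold and $1\leq k\leq(1-\varepsilon)n$, then $I_c(M\times\s^k)\subseteq bP_{2n+k+1}$.
\end{corollary*}

To prove Theorem \ref{C}, we smash with a finite complex that improves the slope on the $E_2$-page, and return by the thick subcategory theorem. This is the method of Hopkins, Palmieri and Smith \cite{HPS}, applied to a variant of the banded vanishing lines of \cite[\S13]{BHS1}. Burklund's bound on torsion exponents \cite{Bur} then takes us from the Moore spectrum to the sphere. The extremal classes are built from the families of Mahowald \cite{Mah} and R.~Cohen \cite{Coh}. We detect them using Adams operations and the calculations of Miller, Ravenel and Wilson \cite{MRW}. At odd primes they are modelled on the algebraic products $\alpha_1\beta_{p^\ell/j}$ studied in \cite{MRW}.

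\subsection{Notation}
\begin{itemize}
\item $\s$ is the sphere spectrum, $\pi_m^s=\pi_m\s$, and $\s/p$ is the Moore spectrum.
\item $BO\an n$ is the $(n-1)$-connected cover of $BO$, and $MO\an n$ is its Thom spectrum. We assume $n\geq4$, and that manifolds have dimension at least $5$.
\item $SG$ is identified with $Q_0\s^0$ by translation.
\item For a prime $p$ we put $q=2p-2$ and $\lambda_p=1/(2p^2-2)=1/((p+1)q)$.
\item $L$ is localization with respect to $p$-local complex $K$-theory. In \S\ref{filtration} and \S\ref{examples} everything is localized at $p$.
\end{itemize}

\subsection{Organization}
In \S\ref{geometry} we relate inertia groups to $K_m(n)$ and bound the Adams filtration of this group from below. Theorem \ref{C} is proved in \S\ref{filtration}. In \S\ref{examples} we construct elements of $K_m(n)$ outside $\im J$. Theorems \ref{A} and \ref{B} are deduced in \S\ref{application}.

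\section{Inertia groups and the unit map of $MO\an n$}\label{geometry}

We begin with two standard results.

\begin{fact}\label{classical}\leavevmode
\begin{itemize}
\item[(a)] \cite{KM,MM} The map $\Theta_m=\pi_m(Top/O)\to\pi_m(G/O)$ has kernel $bP_{m+1}$. It takes values in the subgroup $\pi_m^s/\im J$, and up to sign it sends a homotopy sphere to its framed bordism class. It is onto this subgroup if $m\not\equiv2\pmod4$.
\item[(b)] \cite{Ada,Bou,Rav84} For $m\geq2$, the map $(\pi_m^s)_{(p)}\to\pi_mL\s$ restricts to an isomorphism on the subgroup generated by $\im J$ and, if $p=2$ and $m\equiv1,2\pmod8$, Adams' element $\mu_m$. This element has order $2$ and nonzero image in $\pi_mKO$.
\end{itemize}
\end{fact}

The groups $K_*(n)$ form an ideal of $\pi_*^s$ and decrease with $n$. They vanish for $m<n-1$, since the cofiber $MO\an n/\s$ is $(n-1)$-connected.

\begin{lemma}\label{unit}\leavevmode
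\begin{itemize}
\item[(a)] Let $Z$ be an $(n-2)$-connected complex, and let $h:\Sigma^\infty Z\to\s$ be adjoint to a map $Z\to SG$ that lifts to $SO$. Then the image of $h_*$ lies in $K_*(n)$. In particular, $\im J\subseteq K_m(n)$ for $m\geq n-1$.
\item[(b)] If $N$ is a closed $(n-1)$-connected $m$-manifold and $\Sigma\in I(N)$, then $\Sigma$ with any framing represents an element of $K_m(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The adjoint $\Sigma Z\to BO$ lifts to $BO\an n$, and its Thom spectrum is the cofiber of $\pm h$. So the unit of $MO\an n$ factors through this cofiber.

(b) The fiber of $BO\an n\to BSO$ has homotopy only in degrees $1,\dots,n-2$. An $(n-1)$-connected oriented manifold therefore has a unique $BO\an n$-structure. Hence $[N]=[N\#\Sigma]=[N]+[\Sigma]$ in $\pi_mMO\an n$.
\end{proof}

Next we apply the method of \cite[\S2]{BKS} to a closed $(n-1)$-connected $2n$-manifold $M$. Let $J(M)$ be the image of $\pi_n(M)\to\pi_n(BO)\to\pi_{n-1}^s$, where the first map is induced by the stable tangent bundle.

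\begin{lemma}\label{concordance}
For $k\geq1$, the image of $I_c(M\times\s^k)$ in $\pi^s_{2n+k}/\im J$ is generated by the products $x\rho$, where $\rho\in J(M)$ and $x\in\pi^s_{n+k+1}$ is represented by a homotopy sphere.
\end{lemma}

\begin{proof}
By \cite[Lemma 2.2]{BKS}, $I_c(M\times\s^k)$ is the kernel of $\Theta_{2n+k}\to[\Sigma^kM,Top/O]$. This kernel is the image of the map
\[\textstyle\bigoplus\pi_{n+k+1}(Top/O)\to\pi_{2n+k}(Top/O)\]
induced by the attaching map $\s^{2n-1}\to\bigvee\s^n$ of the top cell of $M$. Only the stable class of the attaching map matters, because $Top/O$ is an infinite loop space.

Represent a basis of $\pi_n(M)$ by embedded spheres with normal bundles $\nu_l$. The collapse maps from $M$ to the Thom spaces $\s^n\cup_{J(\nu_l)}e^{2n}$ have degree one, and they pull the Thom classes back to a basis of $H^n(M)$. In this basis the stable attaching map has components $\pm J(\nu_l)$, and these generate $J(M)$. Finally, the maps $Top/O\to G/O\leftarrow SG$ commute with composition on the right, and in $\pi_*(SG)=\pi_*^s$ composition is the product.
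\end{proof}

The last lemma of this section is essentially due to Stolz \cite{Sto}; see also \cite[\S10]{BHS1}. It rests on the following consequence of the calculations of Stong and Singer.

\begin{fact}[\cite{Stg,Sin}]\label{covers}
The following hold in degrees less than $p^{l/q-2}$. For $p=2$ and $l\equiv0,1,2,4\pmod8$, $H^*(BO\an l;\F_2)$ is generated, as an algebra over the Steenrod algebra, by its class of degree $l$. For odd $p$ and even $l$, $H^*(BU\an l;\F_p)$ is so generated by classes of degree less than $l+q$.
\end{fact}

\begin{lemma}\label{stolz}
There is a constant $C_p$ such that every element of $K_m(n)$ has mod $p$ Adams filtration at least $n/q-\log_pm-C_p$.
\end{lemma}

\begin{proof}
We may assume $n\leq m+1$. Suppose $p^{l/q-2}>2m+3$. For the values of $l$ in Fact \ref{covers}, the following maps vanish on reduced mod $p$ homology through degree $2m+3$:
\[BO\an{l+1}\to BO\an l\quad(p=2),\qquad BO\an{l+q}\to BO\an l\quad(p\text{ odd}).\]
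For odd $p$ we use that $BO$ is $p$-locally a retract of $BU$. By the Thom isomorphism, the induced maps between the spectra $T_l=MO\an l/\s$ vanish on homology in the same range.

An element of $K_m(n)$ is a composite $\s^{m+1}\to T_n\to\Sigma\s$. The second map factors through a string of at least $n/q-\log_pm-C_p$, and at most $n$, maps of the above kind. Regard each of them as a map from a $d$-skeleton to a $(d+1)$-skeleton, starting with $d=m+1$. They then vanish on homology in all degrees, and the lemma follows.
\end{proof}

\section{Adams filtration of $K$-locally trivial classes}\label{filtration}

Let $\overline H$ be the fiber of $\s\to H\F_p$, and let $X_s=\overline H^{\wedge s}\wedge X$ be the canonical Adams tower of $X$. The image of $\pi_mX_s$ in $\pi_mX$ is the filtration subgroup $F^s\pi_mX$. We write $E_2^s(m)$ for the $E_2$-term in filtration $s$ and stem $m$. If $X$ is a finite torsion spectrum, the groups $\pi_mX_s$ are finite and $\lim_s\pi_mX_s=0$.

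\subsection{Banded spectra}
For $0<\lambda<1/q$ and an integer $r\geq1$, put
\[W_\lambda(r)=\{(m,s)\in\Z^2:\ \lambda m+r\leq s\leq m/q-r\}.\]

\begin{defn}\label{banded}
A finite spectrum $X$ is \emph{$\lambda$-banded} if there is an $r$ such that, for all $(m,s)\in W_\lambda(r)$,
\begin{itemize}
\item[(i)] $\pi_mX_s\to\pi_mLX$ is onto, and
\item[(ii)] its kernel maps to zero in $\pi_mX_{s-r}$.
\end{itemize}
\end{defn}

The next lemma is the analogue of the genericity results in \cite{HPS} and \cite[\S13]{BHS1}.

\begin{lemma}\label{thick}
The $\lambda$-banded spectra form a thick subcategory.
\end{lemma}

\begin{proof}
Let $\Phi_sX$ be the fiber of $X_s\to LX$. We claim that $X$ is $\lambda$-banded if and only if, for some $r$,
\begin{equation}\label{phi}
\pi_m\Phi_sX\to\pi_m\Phi_{s-r}X\quad\text{is zero for all }(m,s)\in W_\lambda(r).
\end{equation}
Enlarging $r$ allows for bounded changes in $m$ and $s$. Assume (i) and (ii). By (ii), the image in $\pi_m\Phi_{s-r}X$ of a class in $\pi_m\Phi_sX$ comes from $\pi_{m+1}LX$. It is zero by (i) at $(m+1,s-r)$. Conversely, \eqref{phi} clearly gives (ii). It also shows that the boundary map $\pi_{m+1}LX\to\pi_m\Phi_{s-r}X$ is zero, which gives (i).

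Condition \eqref{phi} is preserved by retracts and by positive and negative suspensions. The functors $\Phi_s$ are exact. So if \eqref{phi} holds with constant $r$ for the outer terms of a cofiber sequence, it holds with constant $2r$ for the middle term.
\end{proof}

Let $Y=\s/p$ for odd $p$, and $Y=\s/2\wedge Cone(\eta)$ for $p=2$.

\begin{fact}\label{Y}\leavevmode
\begin{itemize}
\item[(a)] \cite{Ada,DM81} There is a $K$-equivalence $v:\Sigma^qY\to Y$ that is zero in mod $p$ homology. The cohomology of its cofiber $Y/v$ is free over the exterior algebra $E[Q_0,Q_1]$.
\item[(b)] (\cite{Mil} for odd $p$, and \cite[Theorem 14.1]{BHS1} for $p=2$.) There are $\lambda_0<1/q$ and $r$ with the following property. For $(m,s)\in W_{\lambda_0}(r)$, the map $F^s\pi_mY\to\pi_mLY$ is an isomorphism, and no Adams differential of length greater than $r$ has a nonzero value in stem $m$ and filtration at least $s$.
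\item[(c)] \cite{AD,MW} Suppose that the cohomology of a finite spectrum has zero Margolis homology for $Q_0$, $Q_1$ and one further operation, namely $P_2^1=Sq(0,2)$ if $p=2$ and $P^1$ if $p$ is odd. Then there is a constant $c$ such that $E_2^s(m)=0$ for $s\geq\lambda_pm+c$.
\end{itemize}
\end{fact}

\begin{lemma}\label{Ybanded}
The spectrum $Y$ is $\lambda_0$-banded.
\end{lemma}

\begin{proof}
Condition (i) is part of Fact \ref{Y}(b). A class $y\in\pi_mY_s$ that vanishes in $\pi_mLY$ already vanishes in $\pi_mY$. Suppose its image in $\pi_mY_{s-r}$ is nonzero. Then for some $s'<s-r$, its image $z\in\pi_mY_{s'+1}$ is nonzero and maps to zero in $\pi_mY_{s'}$. There is a largest $t\geq s$ such that $z$ lifts to $\pi_mY_t$. In the exact couple, such a lift gives a nonzero differential from filtration $s'$ to filtration $t$. Its length exceeds $r$, a contradiction.
\end{proof}

\subsection{Finite torsion spectra}

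\begin{lemma}\label{P}
There is a nonzero finite spectrum $P$ with cells in even dimensions such that $P\wedge Y/v$ satisfies the hypothesis of Fact \ref{Y}(c).
\end{lemma}

\begin{proof}
The operations $Q_0$ and $Q_1$ are primitive, so their homology vanishes for any $P$.

For $p=2$, take the eight-cell complex $DA(1)$ of Hopkins and Mahowald \cite{Mat}, whose cohomology is the double of $A(1)$. Here $P_2^1$ acts as the double of $Q_1$, so it has no homology. The coproduct of $P_2^1$ is
\[P_2^1\otimes1+Q_1\otimes Q_1+1\otimes P_2^1,\]
and $Q_1$ acts trivially on $H^*P$ for degree reasons. The K\"unneth formula therefore shows that $P_2^1$ has no homology on $H^*P\otimes H^*(Y/v)$.

For odd $p$, take the stable summand of $\mathbb CP^{p(p-1)}$ whose cohomology has basis $x^{j(p-1)}$, $1\leq j\leq p$. This module is free over the Hopf algebra $\F_p[P^1]/(P^1)^p$, and hence so is its tensor product with any module.
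\end{proof}

\begin{prop}\label{torsion}
Every finite $p$-torsion spectrum is $\lambda_p$-banded.
\end{prop}

\begin{proof}
The spectrum $X=P\wedge Y$ has type $1$, so it generates the thick subcategory of finite $p$-torsion spectra \cite[Theorem 7]{HS}. By Lemma \ref{thick} it is enough to treat $X$. By Lemmas \ref{thick} and \ref{Ybanded}, $X$ is $\lambda_0$-banded, say with constant $r$.

Put $D^s(m)=\im(\pi_mX_s\to\pi_mX_{s-1})$. The derived couple gives exact sequences
\begin{equation}\label{couple}
E_2^{s-1}(m+1)\to D^{s+1}(m)\to D^s(m)\to E_2^s(m)\to D^{s+2}(m-1).
\end{equation}
Since $H^*X$ is free over $E[Q_0]$, the $E_2$-term vanishes in each stem for large $s$. Thus the groups $D^s(m)$ are eventually constant in $s$. Their inverse limit is zero, so $D^s(m)=0$ for large $s$.

The self map $v$ of $X$ lifts to $\Sigma^qX\to\overline H\wedge X$, and so induces a map of towers $\Sigma^qX_s\to X_{s+1}$. On $E_2$ this is the connecting homomorphism of
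\[0\to H_*X\to H_*(X/v)\to H_*\Sigma^{q+1}X\to0.\]
By Lemma \ref{P}, it is an isomorphism above a line of slope $\lambda_p$. Apply the five lemma to \eqref{couple}, using downward induction on $s$ for all stems below a fixed bound. We obtain an integer $c\geq3$ such that
\begin{equation}\label{periodic}
v:D^s(m)\xrightarrow{\ \cong\ }D^{s+1}(m+q)\qquad\text{for }s\geq\max(\lambda_pm,0)+c.
\end{equation}
These maps are compatible with the isomorphisms $v:\pi_mLX\to\pi_{m+q}LX$.

Now let $(m,s)\in W_{\lambda_p}(r+c+1)$. Since $\lambda_0<1/q$, the point $(m+lq,s+l)$ lies in $W_{\lambda_0}(r)$ for large $l$. So $D^{s+l}(m+lq)$ maps onto $\pi_{m+lq}LX$, and \eqref{periodic} gives condition (i) at $(m,s)$. If $y\in\pi_mX_s$ vanishes in $\pi_mLX$, then $v^ly$ vanishes in $\pi_{m+lq}X_{s+l-r}$. By \eqref{periodic}, the image of $y$ in $D^{s-r}(m)\subseteq\pi_mX_{s-r-1}$ is zero. This gives condition (ii).
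\end{proof}

\subsection{The sphere}
Let $p^{e(m)}$ be the exponent of $(\pi_m^s)_{(p)}$. Burklund \cite[Theorem 1.1]{Bur} deduced from the nilpotence theorem that $e(m)=o(m)$.

\begin{theorem}\label{line}
There is a constant $r$ such that, for all large $m$, the map $F^s\pi_m\s\to\pi_mL\s$ is injective for
\[s=\lceil\lambda_pm\rceil+r(e(m)+1)+1.\]
\end{theorem}

\begin{proof}
Let $r$ be a constant for which $\s/p$ is $\lambda_p$-banded, and write $e=e(m)$. For large $m$ we have $s\leq m/q-r$. Then $(m,t)$ and $(m+1,t)$ lie in $W_{\lambda_p}(r)$ whenever $s-er\leq t\leq s$. Put $T^t=\ker(\pi_m\s_t\to\pi_mL\s)$, where $\s_t=\overline H^{\wedge t}$. We claim that for $s-(e-1)r\leq t\leq s$, the image of $T^t$ in $T^{t-r}$ lies in $pT^{t-r}$.

Let $y\in T^t$. By (ii), $y$ vanishes in $\pi_m(\s/p)_{t-r}$. Hence its image in $\pi_m\s_{t-r}$ is $py'$ for some $y'$. The image of $y'$ in $\pi_mL\s$ is killed by $p$, so it is the Bockstein of a class in $\pi_{m+1}L(\s/p)$. By (i), that class lifts to some $z\in\pi_{m+1}(\s/p)_{t-r}$. Subtracting the Bockstein of $z$ from $y'$ does not change $py'$, and it puts $y'$ in $T^{t-r}$. This proves the claim.

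Applying the claim $e$ times, we find that the image of $T^s$ in $\pi_m\s$ lies in $p^e\pi_m\s=0$.
\end{proof}

\begin{cor}\label{plocal}
Let $\varepsilon>0$. For large $n$ and all $m\leq(p+1-\varepsilon)n$, we have $K_m(n)_{(p)}\subseteq\im J$.
\end{cor}

\begin{proof}
We may assume $m\geq n-1$, so that $\im J\subseteq K_m(n)$. The unit of $KO$ factors through $MO\an n$, and $p$-locally it also factors through $L\s$. By Fact \ref{classical}(b), any element of $K_m(n)_{(p)}$ therefore differs by an element of $\im J$ from a class $x\in K_m(n)_{(p)}$ that vanishes in $\pi_mL\s$. By Lemma \ref{stolz}, $x$ has filtration at least
\[\frac m{(p+1-\varepsilon)q}-\log_pm-C_p.\]
For large $m$, Theorem \ref{line} gives $x=0$.
\end{proof}

\section{Homotopy spheres bounding highly connected manifolds}\label{examples}

\subsection{Poles and Adams operations}
For a right $BP_*BP$-comodule $B$, write $H^s(B)=\Ext^s_{BP_*BP}(BP_*,B)$. We compute it by the normalized cobar complex, with differential $d$. Put
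\[A=BP_*/p,\qquad\Gamma=BP_*BP/p,\qquad I=(p,v_1,v_2,\dots).\]
The \emph{Thom reduction} is the map from the Adams--Novikov to the Adams spectral sequence. On cochains it kills $I$. We use the chromatic exact sequences
\begin{equation}\label{chromatic}
0\to BP_*\to BP_*\otimes\mathbb Q\to N^1\to0,\qquad0\to N^1\to v_1^{-1}N^1\to N^2\to0.
\end{equation}
They are realized by the cofiber sequences $\s\to H\mathbb Q\to\s/p^\infty$ and $\s/p^\infty\to L(\s/p^\infty)\to\Sigma^2C$, where $C$ is the fiber of $\s\to L\s$ \cite{Rav84}. The kernel of $p$ on $N^2$ is $A/v_1^\infty$.

\begin{fact}[{\cite[\S\S3--6]{MRW}; see also \cite[\S5.2]{Rav}}]\label{mrw}
There are elements $x_r\in v_2^{-1}BP_*$ with $x_r\equiv v_2^{p^r}\pmod{p,v_1}$, and integers $a_r$, with the following properties.
\begin{itemize}
\item[(a)] In positive degrees, $H^0(v_2^{-1}A/v_1^\infty)$ has a basis of elements $x_r^s/v_1^l$ with $s>0$, $p\nmid s$ and $1\leq l\leq a_r$. In each monomial of $x_r$, the exponents of $v_1,v_2,v_3$ have sum at least $p^r$. (This is visible in the defining formulas, which begin $x_0=v_2$, $x_1=v_2^p-v_1^pv_2^{-1}v_3$.)
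\item[(b)] For odd $p$, we have $a_0=1$ and $a_r=p^r+p^{r-1}-1$ for $r\geq1$. In positive degrees, $H^0(v_2^{-1}N^2)$ is generated by elements $x_r^s/(p^{e+1}v_1^l)$ with $s>0$, $0\leq e\leq r$, $p^e\mid l$ and $1\leq l\leq a_{r-e}$.
\item[(c)] For odd $p$, $H^2(v_1^{-1}A)=0$, and $H^1(v_1^{-1}N^1)$ vanishes in nonzero degrees.
\end{itemize}
\end{fact}

For the rest of this section, $i=p^\ell$ with $\ell\geq2$.

\begin{lemma}\label{pole}
Let $b\in v_1^{-1}A$ have degree $q(pi+1)$. Suppose that $db$ lies in $\Gamma$ but not in $I^2\Gamma$. Then $v_1^{i-2}b\notin A$.
\end{lemma}

\begin{proof}
Suppose $v_1^{i-2}b\in A$. The class of $b$ in $A/v_1^\infty$ is primitive, so it is a combination of the elements $x_r^s/v_1^l$. Writing $t=sp^r$, the degree condition reads
\[(p+1)t-l=pi+1.\]
Different basis elements thus have different pole orders $l$, so only those with $l\leq i-2$ occur. For these, $t<i$, and hence $t-l=p(i-t)+1\geq2$. By Fact \ref{mrw}(a), each monomial of $b$ having a pole has exponent sum at least $2$. The same holds for the other monomials, because no generator $v_j$ has degree $q(pi+1)$.

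Thus $v_1^lb\in I^{l+2}A$ for large $l$. Since $I$ is invariant and $v_1$ is invariant mod $p$, we get $v_1^l\,db\in I^{l+2}\Gamma$. As $\Gamma$ is a polynomial ring, $db\in I^2\Gamma$, a contradiction.
\end{proof}

For $\kappa\in\Z_{(p)}^\times$, the series $\kappa^{-1}[\kappa](x)$ is a strict isomorphism from the universal $p$-typical formal group law $F$ to $\kappa^{-1}F(\kappa x,\kappa y)$. It is classified by a ring map
\[\theta_\kappa:BP_*BP\to BP_*\]
such that $\theta_\kappa\eta_L$ is the identity and $\theta_\kappa\eta_R$ is multiplication by $\kappa^w$ in degree $2w$. Composing a coaction with $1\otimes\theta_\kappa$ gives the Adams operations, a natural action of $\Z_{(p)}^\times$ on comodules that respects tensor products and fixes primitives. For any subgroup $U\subseteq\Z_{(p)}^\times$ we obtain restriction maps $H^s(B)\to H^s(U;B)$, compatible with products and connecting homomorphisms. On the comodules in \eqref{chromatic}, $\kappa$ acts in degree $2w$ by $\kappa^w$.

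\subsection{The prime $2$}
For $j\geq5$, Mahowald \cite{Mah} constructed $\eta_j\in\pi^s_{2^j}$ detected by $h_1h_j$ in the Adams spectral sequence. The image of $J$ in this stem has Adams filtration at least $3$. By Fact \ref{classical}(b), we may therefore choose $\eta_j$ to vanish in $\pi_*L\s$.

\begin{theorem}\label{two}
Let $n$ be a multiple of $8$ with $8\leq n\leq2^{j-1}-8$, and let $\rho$ generate the image of $J$ in $\pi^s_{n-1}$. Then $\rho\eta_j$ and $\eta\rho\eta_j$ lie in $K_*(n)$ but not in $\im J$.
\end{theorem}

\begin{proof}
Both products lie in the ideal $K_*(n)$ because $\rho$ does. By Fact \ref{classical}(b), $\pi_mC\to\pi_m\s$ is injective for $m\geq2$, and its image meets $\im J$ trivially. So we regard $\eta_j$ as an element of $\pi_*C$, and show that the products are nonzero there.

Put $i=2^{j-2}$, and let $y\in H^0(N^2)$ be the Hurewicz image of $\eta_j$. It has degree $2(2i+1)$ and is fixed by the Adams operation of $-1$, so $2y=0$. Write $y=b/2$ with $b\in v_1^{-1}A$ and $db\in\Gamma$. By the geometric boundary theorem \cite[Theorem 2.3.4]{Rav}, $\eta_j$ is represented in $H^2(BP_*)$ by $dz/2$, where $z$ is any lift of $db$ to a cochain in $BP_*BP$. If $db$ were in $I^2\Gamma$, we could take $z\in I^2BP_*BP$. Then $dz/2$ would vanish modulo $I$, whereas its Thom reduction is $h_1h_j\neq0$. Hence Lemma \ref{pole} applies, and $v_1^{i-2}y\neq0$. Put $a=n/2\leq i-4$. Then
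\begin{equation}\label{nonzero}
v_1^ay\neq0\quad\text{and}\quad v_1^{a+1}y\neq0.
\end{equation}

Let $U=\{\pm1\}\times\langle5\rangle$, and let $\chi_{-1},\chi_5:U\to\Z/2$ be dual to the generators $-1$ and $5$. The element $\eta$ is represented by $d(v_1/2)$, which restricts to the cocycle $\kappa\mapsto\frac{\kappa-1}2v_1$. Modulo $2$ this is $\chi_{-1}v_1$.

Let $2^e$ be the $2$-part of $5^a-1$. Since $8\mid n$, the class of $\rho$ in $H^1(BP_*)$ has order $2^e$ \cite{Ada}, \cite[\S5.3]{Rav}. It is therefore represented by $d(g/2^e)$, where $g\in BP_n$ reduces to a nonzero invariant of $A$. The only such invariant is $v_1^a$. So the class of $\rho$ restricts to $\kappa\mapsto\frac{\kappa^a-1}{2^e}g$, which is $\chi_5v_1^a$ modulo $2$.

It follows that $\rho\eta_j$ and $\eta\rho\eta_j$ are represented by classes in $H^1(N^2)$ and $H^2(N^2)$ whose restrictions to $U$ are
\[\chi_5\,v_1^ay\qquad\text{and}\qquad\chi_5\chi_{-1}\,v_1^{a+1}y.\]
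We show that both are nonzero. In each case let $B$ be the relevant homogeneous part of $N^2$, and let $2w$ be its degree.

In the first case $w$ is odd. If a coboundary $\kappa\mapsto(\kappa^w-1)u$ vanishes at $-1$, then $2u=0$, so it also vanishes at $5$. Our cocycle vanishes at $-1$ but not at $5$, by \eqref{nonzero}. Thus it is not a coboundary.

In the second case $w$ is even. Then $H^1(\{\pm1\};B)$ is the $2$-torsion subgroup of $B$, on which $5$ acts trivially. Since $\langle5\rangle$ is infinite cyclic, the Hochschild--Serre spectral sequence embeds this subgroup in $H^2(U;B)$ by $u\mapsto\chi_5\chi_{-1}u$. Our class is nonzero by \eqref{nonzero}.

Finally, $N^2$ is concentrated in even degrees. Differentials in the Adams--Novikov spectral sequence of $C$ therefore have length at least $3$, and cannot hit either class.
\end{proof}

\subsection{Odd primes}
Let $p$ be odd. Recall from \cite[Part III]{CLM} that
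\[H_*(\Omega^2\s^{q+1};\F_p)=E[u_0,u_1,\dots]\otimes\F_p[y_1,y_2,\dots],\qquad|u_l|=p^lq-1,\quad|y_l|=p^lq-2.\]
The derivation $Q_1$ sends $u_{l+1}$ to a nonzero multiple of $y_l^p$ for $l\geq1$, and kills the other generators. Give $u_l$ and $y_l$ weight $p^l$. Let $D$ be the Snaith summand of $\Sigma^\infty\Omega^2\s^{q+1}$ of weight $pi=p^{\ell+1}$. We use Cohen's family of filtration two in the Moore spectrum, together with the factorization by which it is constructed.

\begin{fact}[\cite{Coh}; see also \cite{HK}]\label{cohen}
For large $\ell$ there are maps
\[g:\s^{q(pi+1)-2}\to D\wedge\s/p,\qquad f:D\to\s,\]
such that $\xi=(f\wedge1)g$ is detected in the Adams spectral sequence of $\s/p$ by a nonzero multiple of $h_0h_{\ell+1}$ on the bottom cell.
\end{fact}

\begin{lemma}\label{D}
The spectrum $D$ is a finite torsion spectrum with cells in dimensions $piq-2i$ to $piq-1$. If $E(1)$ is the Adams summand of $K$-theory, then $E(1)_mD=0$ for $m\equiv-3\pmod q$.
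\end{lemma}

\begin{proof}
The rational homology of $\Omega^2\s^{q+1}$ has weight at most $1$. A monomial of weight $pi$ does not involve $u_0$ and has at most $i$ factors. This gives the first statement.

The $Q_1$-homology in weight $pi$ has basis $y_{\ell+1}$ and $u_1(y_1\cdots y_\ell)^{p-1}$, in degrees $-2$ and $-1$ modulo $q$. By the Atiyah--Hirzebruch spectral sequence, $K(1)_mD=0$ for $m\equiv-3\pmod q$. The finitely generated $\Z_{(p)}$-module $E(1)_mD$ is then divisible by $p$, so it is zero.
\end{proof}

\begin{theorem}\label{odd}
Put
\[\nu=\Bigl\lceil\frac{\ell+3}2\Bigr\rceil,\qquad a=i-1-p^\nu,\qquad n=aq,\qquad m=q(pi+1+a)-3.\]
For large $\ell$, the group $K_m(n)_{(p)}$ is not contained in $\im J$.
\end{theorem}

\begin{proof}
The $p$-primary image of $J$ is zero in degree $m$, so we need only find a nonzero element of $K_m(n)_{(p)}$.

\textbf{Step 1: Construction.} Let $V=\s^{n-1}\cup_pe^n$, and let $\kappa_0$ be an integer that generates $\Z_p^\times$ topologically. The Adams conjecture provides a map $\varphi:BSO\to G/O$ whose composite with $G/O\to BSO$ is $\psi^{\kappa_0}-1$ \cite[Chapter 5]{MM}. Let $\beta$ generate $\pi_nBSO$. Then $\varphi\beta$ maps to $p\omega$, where $\omega=\frac1p(\kappa_0^{n/2}-1)\beta$. Compare the sequence $V\to\s^n\xrightarrow{p}\s^n$ with the fibration $SG\to G/O\to BSO$. We obtain a map $\bar\alpha:V\to SG$ that lifts
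\begin{equation}\label{lift}
V\longrightarrow\s^n\xrightarrow{\ \beta\ }BSO\xrightarrow{\ \varphi\ }G/O
\end{equation}
and restricts to $\pm J(\omega)$ on the bottom cell. The order of $\im J$ in degree $n-1$ is the $p$-part of $\kappa_0^{n/2}-1$, so $J(\omega)$ has order $p$. Regard $\bar\alpha$ also as a stable map $\Sigma^{n-1}\s/p\to\s$, and define
\[x=\bar\alpha\circ\Sigma^{n-1}\xi\in\pi_m\s.\]

\textbf{Step 2: The element $x$ lies in $K_m(n)$.} Let $Z$ be the $m$-fold suspension of the Spanier--Whitehead dual of $D$. Dualizing $f$ and $g$ writes $\pm x$ as a stable composite
\[\s^m\longrightarrow Z\xrightarrow{\ g'\ }V\xrightarrow{\ \bar\alpha\ }\s.\]
By Lemma \ref{D}, the cells of $Z$ have dimensions $n+q-2$ to $n+q+2i-3$. Since $n/i$ tends to $q\geq4$, these are at most $2n-4$ for large $\ell$. By the Freudenthal theorem, we may take $Z$ to be an $n$-connected space and $g'$ to be a map of spaces.

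The composite $Z\to V\to\s^n\to BSO$ lies in the summand $\widetilde{E(1)}{}^0(Z)=E(1)_mD$ of $\widetilde{KO}{}^0(Z)$, because $q$ divides $n$. It is null by Lemma \ref{D}. By \eqref{lift}, the map $\bar\alpha g':Z\to SG$ becomes null in $G/O$, so it lifts to $SO$. Now apply Lemma \ref{unit}(a).

\textbf{Step 3: A pole associated with $\xi$.} The Adams--Novikov filtration of $\xi$ is at most $2$ and is congruent to $2$ modulo $q$. So $\xi$ is represented by a cocycle $c\in\Gamma\otimes_A\Gamma$. The map from $H^*(BP_*/I)$ to the Adams $E_2$-term of $\s/p$ is split injective, as one sees by killing the exterior generators of the dual Steenrod algebra. After changing $c$ by a coboundary and $\xi$ by a unit, Fact \ref{cohen} therefore gives
\[c\equiv t_1\otimes t_1^{pi}\pmod I.\]
By Fact \ref{mrw}(c), $c=d\gamma=1\otimes\gamma-\Delta\gamma+\gamma\otimes1$ for some $\gamma\in v_1^{-1}\Gamma$.

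Let $\kappa=(1+p)^{-1}$, and let $\theta:\Gamma\to A$ be the reduction of $\theta_\kappa$. It classifies the automorphism inverse to $[1+p](x)=x+v_1x^p+\cdots$. Hence $\theta\eta_L=\theta\eta_R=\mathrm{id}$ and $\theta(t_1)=v_1$. Also $\theta(t_j)\in IA$ for every $j\geq1$, for degree reasons. Since $[1+p]$ commutes with all isomorphisms of formal group laws, $(\theta\otimes1)\Delta=(1\otimes\theta)\Delta$. For $b=\theta(\gamma)\in v_1^{-1}A$, we obtain
\[db=\eta_Rb-\eta_Lb=(1\otimes\theta)c-(\theta\otimes1)c.\]
The right side lies in $\Gamma$. Since $c$ is normalized, it is congruent to $-v_1t_1^{pi}$ modulo $I^2\Gamma$. As $a\leq i-2$, Lemma \ref{pole} shows that
\begin{equation}\label{oddpole}
v_1^ab/p\neq0\quad\text{in }N^2.
\end{equation}

\textbf{Step 4: The element $x$ is nonzero.} The element in \eqref{oddpole} has degree $2w$, where
\[w=(p-1)\bigl((p+1)i-p^\nu\bigr).\]
Thus $p^{\nu+1}$ divides $\kappa^w-1$. We claim that $p^\nu$ kills $H^0(N^2)\subseteq H^0(v_2^{-1}N^2)$ in degree $2w$. Consider a generator as in Fact \ref{mrw}(b). From $p^e\leq l\leq a_{r-e}<p^{r-e+1}$ we get $2e\leq r$. From
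\[p^r<sp^r(p+1)-l=w/(p-1)<p^{\ell+2}\]
we get $r\leq\ell+1$. Hence $e+1\leq\nu$, as claimed.

Now $v_1^a\gamma/p$ is a $1$-cocycle with coefficients in $N^2$. Suppose it equals $dz$ with $z\in N^2$. Then $pz$ is primitive, so $p^{\nu+1}z=0$. Applying $1\otimes\theta_\kappa$ gives
\[v_1^ab/p=(\kappa^w-1)z=0,\]
contrary to \eqref{oddpole}. So this cocycle is nonzero in $H^1(N^2)$. By Fact \ref{mrw}(c), its connecting image $v_1^ac/p$ is nonzero in $H^2(N^1)$.

The stable map $\bar\alpha$ lifts to a map $\Sigma^n\s/p\to\s/p^\infty$. In $BP$-homology this sends $1$ to a multiple of $v_1^a/p$. The multiple is nonzero, because the $e$-invariant detects $J(\omega)$. Under the isomorphism $\pi_m\s\cong\pi_{m+1}(\s/p^\infty)$, the element $x$ is therefore represented by a unit times $v_1^ac/p$. Adams--Novikov differentials for $\s/p^\infty$ have length at least $2p-1$, so they cannot hit this class. Hence $x\neq0$.
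\end{proof}

\begin{rmk}
The elements constructed in Theorems \ref{two} and \ref{odd} vanish in $\pi_*L\s$. By Lemma \ref{stolz}, they also show that the slope in Theorem \ref{C} cannot be lowered at any prime.
\end{rmk}

\section{Inertia groups of highly connected manifolds and of $M^{2n}\times\s^k$}\label{application}

We first combine the primes. For uniformity over the odd primes we use \cite[Theorem 3.2]{BHS2}: if $n\geq176$ and $2n+2\leq m\leq3n-4$, then $K_m(n)_{(p)}\subseteq\im J$ for every odd $p$.

\begin{prop}\label{integral}
Let $\varepsilon>0$. For large $n$ and all $m\leq(3-\varepsilon)n$, we have $K_m(n)\subseteq\im J$.
\end{prop}

\begin{proof}
We may assume $\varepsilon\leq\frac12$ and $m\geq n-1$. The $2$-primary part is Corollary \ref{plocal}. Put $n'=\lceil m/(3-\varepsilon)\rceil\leq n$, so that $K_m(n)\subseteq K_m(n')$. For large $n$ we have $n'\geq176$ and $2n'+2\leq m\leq3n'-4$. The quoted theorem then handles all odd primes.
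\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Corollary \ref{plocal} and Proposition \ref{integral} give $\liminf\alpha_p(n)/n\geq p+1$ and $\liminf\alpha(n)/n\geq3$. For $n=2^{j-1}-8$, Theorem \ref{two} gives
\[\alpha(n)\leq\alpha_2(n)\leq2^j+n-1=3n+15.\]
For odd $p$, the ratio $m/n$ in Theorem \ref{odd} tends to $p+1$ as $\ell\to\infty$. This determines the lower limits.

For arbitrary $n$, put $n'=8\lceil n/8\rceil$, and take the least $j$ with $2^{j-1}\geq n'+8$. Theorem \ref{two} gives $\alpha(n)\leq\alpha(n')\leq2^j+n'-1<5n'+32$.
\end{proof}

\begin{theorem}\label{inertia}
Let $\varepsilon>0$ and let $m$ be large. If $N$ is a closed $\lfloor(\frac13+\varepsilon)m\rfloor$-connected $m$-manifold, then $I(N)\subseteq bP_{m+1}$.
\end{theorem}

\begin{proof}
Put $n=\lfloor(\frac13+\varepsilon)m\rfloor+1$, and let $\Sigma\in I(N)$. By Lemma \ref{unit}(b) and Proposition \ref{integral}, the framed bordism class of $\Sigma$ lies in $\im J$. By Fact \ref{classical}(a), $\Sigma\in bP_{m+1}$.
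\end{proof}

The last theorem contains the Corollary of the introduction. Taking $n=2^{j-1}-8$, it also gives Theorem \ref{A}(2).

\begin{theorem}\label{products}
Let $M$ be a closed $(n-1)$-connected $2n$-manifold.
\begin{itemize}
\item[(a)] Let $\varepsilon>0$. If $n$ is large in terms of $\varepsilon$, and $1\leq k\leq(1-\varepsilon)n$, then $I_c(M\times\s^k)\subseteq bP_{2n+k+1}$.
\item[(b)] Suppose that $8\mid n$, that $8\leq n\leq2^{j-1}-8$, and that $\pi_n(M)\to\pi_n(BO)$ is onto. Then $I_c(M\times\s^k)\not\subseteq bP_{2n+k+1}$ for $k=2^j-n-1$ and $k=2^j-n$.
\end{itemize}
The surjectivity in (b) holds for the sphere bundle of a generator of $\pi_n(BO(n+1))$.
\end{theorem}

\begin{proof}
(a) The products $x\rho$ in Lemma \ref{concordance} lie in the ideal $K_*(n)$, because $\rho$ does. They lie in $\im J$ by Proposition \ref{integral}.

(b) The group $J(M)$ contains a generator $\rho$ of $\im J$. By Fact \ref{classical}(a), both $\eta_j$ and $\eta\eta_j$ are represented by homotopy spheres. By Lemma \ref{concordance}, $I_c(M\times\s^k)$ contains a homotopy sphere representing $\rho\eta_j$ when $k=2^j-n-1$, and one representing $\eta\rho\eta_j$ when $k=2^j-n$. By Theorem \ref{two}, neither lies in $bP_{2n+k+1}$.

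Finally, an $\s^n$-bundle over $\s^n$ has a section. Along it, the stable tangent bundle of the total space is the stable class of the defining vector bundle. This proves the last assertion.
\end{proof}

\end{document}
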